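\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newcommand{\vp}{\varphi}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Fut}{Fut}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}

\title{Long-time Dynamics of the Wasserstein Gradient Flow\\ of Mabuchi's K-energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent\textbf{Abstract:} The gradient flow of Mabuchi's K-energy in the Wasserstein metric is a drift-diffusion equation whose drift is found by solving a complex Monge-Amp\`ere equation. It arises in the dynamical approach of Berman and \"Onnheim to K\"ahler-Einstein metrics. On the Riemann sphere it is the Keller-Segel equation with the critical mass $8\pi$. In higher dimensions there are two obstacles to a long-time theory. The linearized Monge-Amp\`ere operator may degenerate, and the K-energy is not coercive when there are holomorphic vector fields. We prove a Yau-Tian-Donaldson type theorem for this flow. On a Fano manifold whose background metric is invariant under a maximal compact group of automorphisms, the flow converges smoothly to a K\"ahler-Einstein metric if and only if the manifold is K-polystable. The initial volume form is arbitrary. If the manifold is strictly K-semistable, every solution blows up in infinite time. If the Futaki invariant is non-zero, every solution blows up in finite time. We also identify the analogue of the critical mass. On every compact K\"ahler manifold, all solutions are global when the coupling constant is at most the $\delta$-invariant, the endpoint included. This threshold is sharp on every toric Fano manifold.
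\end{abstract}

\section{\large Introduction}

Berman and \"Onnheim \cite{BO} proposed to approach K\"ahler-Einstein metrics through the gradient flow of the K-energy on the Wasserstein space of probability measures. Let $(X,\omega)$ be a compact connected K\"ahler manifold of complex dimension $n$. Given $\gamma\in\mathbb R$ and $h\in C^\infty(X)$, the flow reads
\begin{equation}\label{flow}
\left\{\begin{array}{l}
\partial_t\rho=\Delta\rho+\dv\big(\rho\,\nabla(\gamma\vp-h)\big),\\[2mm]
\omega_\vp^n=\rho\,\omega^n,\qquad \omega_\vp:=\omega+\ddb\vp>0 .
\end{array}\right.
\end{equation}
The operators $\Delta$, $\nabla$ and $\dv$ belong to the fixed metric $\omega$. Integrals are taken against the probability measure $\dd V$ proportional to $\omega^n$. The unknown $\rho(\cdot,t)$ lies in the set $\cP$ of smooth positive functions with integral $1$. By Yau's theorem \cite{Y}, each $\rho\in\cP$ determines a unique potential $\vp=\vp_\rho$ with $\int\vp=0$.

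With Aubin's functionals $I$ and $J$, the entropy, the energy and the free energy of $\rho$ are
\begin{equation}\label{free}
\Ent(\rho):=\int\rho\log\rho,\qquad E(\rho):=(I-J)(\vp_\rho),\qquad \cF(\rho):=\Ent(\rho)-\gamma E(\rho)-\int h\rho .
\end{equation}
The system (\ref{flow}) is the Wasserstein gradient flow of $\cF$. Its stationary solutions satisfy $\omega_\vp^n=c\,e^{h-\gamma\vp}\omega^n$ for a constant $c$. We speak of the \emph{Fano case} if
\begin{equation}\label{fano}
\omega\in2\pi c_1(X),\qquad \Ric\omega-\omega=\ddb h,\qquad \int e^h=1 .
\end{equation}
The stationary equation is then $\Ric\omega_\vp=\gamma\omega_\vp+(1-\gamma)\omega$. For $\gamma=1$ it is the K\"ahler-Einstein equation, and $\cF$ is Mabuchi's K-energy up to a constant.

\subsection{\normalsize Existing research works}

If $n=1$, the second equation in (\ref{flow}) is $\Delta\vp=\rho-1$, and we obtain the Keller-Segel equation in the form of J\"ager-Luckhaus \cite{JL}. In the Fano case its total mass is $8\pi\gamma$. In the plane, solutions of the Keller-Segel equation are global below the mass $8\pi$ and blow up in finite time above it \cite{BDP}. At the mass $8\pi$ they are global and may concentrate in infinite time \cite{BCM,W}. See \cite{CS} for recent results on closed surfaces.

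For $n\ge2$, Berman-\"Onnheim \cite{BO} treat a real analogue of (\ref{flow}) on $\mathbb R^n$, which corresponds to toric varieties. There the potential is convex and has bounded gradient. They construct weak solutions and derive them from a particle system, and they defer the questions of regularity and large-time behavior. They also point out that the threshold for boundedness from below of the free energy is an analogue of the Keller-Segel critical mass. In our notation this threshold is
\begin{equation}\label{delta}
\delta:=\sup\Big\{\lambda:\ \inf_{\cP}\,(\Ent-\lambda E)>-\infty\Big\}.
\end{equation}
We know of no published long-time result for the complex system (\ref{flow}) with $n\geq2$ and $\gamma\neq0$. Three questions are basic. Does $\delta$ govern global existence? What happens at $\gamma=\delta$? Does the flow find a K\"ahler-Einstein metric whenever there is one?

The stationary theory is well developed. The number $\delta$ is positive by \cite{T87}. In the Fano case it equals the algebraic $\delta$-invariant \cite{B13,Z}, so $X$ is K-semistable if and only if $\delta\ge1$ \cite{FO,BJ}. A Fano manifold has a K\"ahler-Einstein metric if and only if it is K-polystable \cite{B16,CDS,T15}. We also use the following two results. The first collects estimates of Ko\l odziej \cite{K98,K08}, Demailly et al.\ \cite{DDG} and Chen-He \cite{CH}. For $n=1$ it is linear elliptic theory.

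\begin{thmA}
Let $\rho\in\cP$.
\begin{enumerate}
\item[$(1)$] For $q>1$ there is $\alpha=\alpha(n,q)\in(0,1)$ such that a bound on $\|\rho\|_{L^q}$ implies a bound on $\|\vp_\rho\|_{C^\alpha}$.
\item[$(2)$] For $q>2n$, a bound on $\|\log\rho\|_{W^{1,q}}$ implies a bound on $\|\vp_\rho\|_{W^{3,q}}$.
\end{enumerate}
\end{thmA}

The second is due to Darvas-Rubinstein \cite{DR}. Let $G$ be the identity component of $\mathrm{Aut}(X)$.

\begin{thmB}
In the Fano case with $\gamma=1$, suppose that $X$ has a K\"ahler-Einstein metric. Then $\cF$, viewed as a function of $\omega_\vp$, is $G$-invariant. There are $c,C>0$ with $\cF\geq c\,\inf_{g\in G}J(g^*\omega_\vp)-C$.
\end{thmB}

\subsection{\normalsize Main results}

Each $\rho_0\in\cP$ generates a unique smooth solution of (\ref{flow}) on a maximal interval $[0,T_*)$; see Sect.\,2. The word \emph{solution} always has this meaning. We call $\omega$ \emph{maximally symmetric} if it is invariant under a maximal compact subgroup of $G$. Such metrics exist on every Fano manifold, by averaging. The condition is empty if $G$ is trivial.

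\begin{thm}\label{main1}
Consider the Fano case with $\gamma=1$ and $\omega$ maximally symmetric. The following statements are equivalent:
\begin{enumerate}
\item[$1.$] $X$ is K-polystable;
\item[$2.$] Some solution of (\ref{flow}) has bounded entropy on $[0,T_*)$;
\item[$3.$] Every solution of (\ref{flow}) is global, and $\omega_{\vp(t)}$ converges in $C^\infty$ to a K\"ahler-Einstein metric as $t\to\infty$.
\end{enumerate}
\end{thm}

No symmetry or smallness is required of $\rho_0$, and the flow is not corrected by automorphisms.

Next we describe how convergence fails. Let $\cK$ be the finite-dimensional space of real functions $\xi$ with $\int\xi=0$ for which $g^{j\bar k}\xi_{\bar k}\partial_j$ is holomorphic. In the Fano case the Futaki invariant \cite{Fu} of $\xi\in\cK$ is $\Fut(\xi):=\int\nabla\xi\cdot\nabla h$.

\begin{thm}\label{main2}
Consider the Fano case with $\gamma=1$.
\begin{enumerate}
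\item[$(1)$] If $X$ is K-semistable but not K-polystable, then every solution is global and $\limsup_{t\to\infty}\Ent(\rho(t))=\infty$.
\item[$(2)$] If $\omega$ is maximally symmetric and the Futaki invariant of $X$ is non-zero, then every solution blows up in finite time. For each $\xi\in\cK$ with $\Fut(\xi)>0$,
\[
T_*\le\frac{1}{\Fut(\xi)}\Big(\max\xi-\int\xi\rho_0\Big).
\]
\end{enumerate}
\end{thm}

For example, (1) applies to Tian's deformations of the Mukai-Umemura threefold \cite{T97}, and (2) applies to $\mathbb P^2$ blown up at a point. By contrast, the normalized K\"ahler-Ricci flow exists for all time on every Fano manifold \cite{Cao}.

Our last result concerns the critical coupling.

\begin{thm}\label{main3}
\begin{enumerate}
\item[$(1)$] Let $(X,\omega)$ and $h$ be arbitrary. If $\gamma\le\delta$, then every solution of (\ref{flow}) is global. If $\gamma<\delta$, then every solution converges in $C^\infty$ to a stationary solution.
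\item[$(2)$] In the Fano case, suppose that $X$ is toric and $\omega$ is invariant under the compact torus. Then all solutions are global if and only if $\gamma\le\delta$.
\end{enumerate}
\end{thm}

The endpoint $\gamma=\delta$ matters for geometry. It is the K\"ahler-Einstein value on $\mathbb P^n$ and on every strictly K-semistable manifold.

Two questions remain open. If $X$ is K-unstable with zero Futaki invariant, our results show that every solution with $\gamma=1$ is unbounded, but they do not decide whether $T_*$ is finite. We also do not know whether the symmetry of $\omega$ is needed for $1\Rightarrow3$ in Theorem \ref{main1}.

\subsection{\normalsize Methodology and structure of the article}

\subsubsection{Regularity under an energy bound}

Sects.\,2 and 3 show that a bound on $E$ controls all derivatives of a solution. We first deduce regularity from the smallness of a monotone scale-invariant density. This is the scheme of Struwe \cite{St}, which Hsieh-Yu \cite{HY} carried out for the Keller-Segel equation. Here the relevant density is the Lelong ratio of $\omega_\vp$. It makes the drift small in a critical Morrey space, where potential estimates of Adams type \cite{Ad} apply. Compare the linear theory of Morrey drifts in \cite{Ki}.

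For higher regularity we use the function $p=\log\rho+\gamma\vp-h$. Its evolution equation contains no second derivatives of $\vp$, but it contains $\partial_t\vp$. The latter solves an elliptic equation whose ellipticity is not yet controlled. We estimate it in $L^1$ by an energy argument and in $L^\infty$ by an auxiliary Monge-Amp\`ere equation. Interpolation gives a bound which is sublinear in $\|p\|_{W^{2,q}}$, and this closes the estimate.

\subsubsection{The critical coupling}

At $\gamma=\delta$ the free energy alone does not bound $E$. However, $\Delta\vp\ge-n$ prevents $\min\rho$ from reaching zero in finite time. In Sect.\,4 we prove that a positive lower bound on $\rho$ improves the constant $\delta$ by a definite factor. This plays the role of the improved logarithmic Hardy-Littlewood-Sobolev estimate in \cite{BCM}.

\subsubsection{Holomorphic vector fields}

In Sect.\,5 we show that in the Fano case each $\xi\in\cK$ satisfies
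\[
\frac{\dd}{\dd t}\int\xi\rho=\Fut(\xi)+(\gamma-1)\int\xi\rho .
\]
This replaces the second-moment identity of the Keller-Segel equation, and it yields all our finite-time blow-up results. On a K\"ahler-Einstein manifold with $\gamma=1$ it is a conservation law, which keeps the solution from escaping along $G$. The argument is related to the balancing of measures in \cite{BLY}.

\subsection{\normalsize Notations}

\begin{itemize}
\item We write $\omega=ig_{j\bar k}\,\dd z^j\wedge\dd\bar z^k$. The Riemannian metric is scaled so that $\Delta f=g^{j\bar k}f_{j\bar k}$ and $\nabla f\cdot\nabla u=\mathrm{Re}\,(g^{j\bar k}f_ju_{\bar k})$. Thus $n+\Delta\vp>0$. The symbols $\Delta_\vp$ and $|\cdot|_\vp$ refer to $\omega_\vp$.
\item $\cE$ is the Monge-Amp\`ere energy, that is, the primitive of $\vp\mapsto\omega_\vp^n/\int_X\omega^n$ with $\cE(0)=0$. It is concave. For $\vp=\vp_\rho$ and any $\sigma\in\cP$ we have the standard relations (see \cite{BBGZ})
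\begin{equation}\label{Efacts}
J(\vp)=-\cE(\vp),\qquad \frac1nJ(\vp)\le E(\rho)\le nJ(\vp),\qquad E(\sigma)\ge\cE(\vp)-\int\vp\sigma,
\end{equation}
with equality in the last one for $\sigma=\rho$. The first variation of $E$ is $-\vp$.
\item Along a solution we set $F:=\log\rho$, $b:=\nabla(\gamma\vp-h)$ and $p:=F+\gamma\vp-h$. Then
\begin{equation}\label{diss}
\partial_t\rho=\dv(\rho\nabla p),\qquad \frac{\dd}{\dd t}\cF(\rho)=-\mathcal D,\qquad\text{where }\mathcal D:=\int\rho\,|\nabla p|^2 .
\end{equation}
\item $\|\cdot\|_q$ is the norm of $L^q(\dd V)$. With geodesic balls $B_r(x)$, we put
\[
m_f(r):=\sup_x\fint_{B_r(x)}|f|,\qquad \|f\|_{q,\lambda}:=\sup_{x,\;0<r\le1}r^\lambda\Big(\fint_{B_r(x)}|f|^q\Big)^{1/q}.
\]
\item Constants $C$, and those implicit in $\lesssim$, may always depend on $X,\omega,h,\gamma$ and on fixed exponents.
\end{itemize}

\section{\large Pointwise estimates of solutions with bounded energy}

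We begin with local existence. Fix an integer $k>n+2$. The Monge-Amp\`ere operator is a polynomial map from $H^{k+2}$ to $H^k$. By the inverse function theorem, near each point of $\cP$ the map $\rho\mapsto\vp_\rho$ extends to a real-analytic map from $\{\rho\in H^k:\int\rho=1\}$ to $H^{k+2}$. So (\ref{flow}) is a semilinear heat equation whose nonlinearity is locally Lipschitz from $H^k$ to $H^{k-1}$. It has a unique local solution, which is smooth by the usual bootstrap. For $0<\tau\le t$,
\begin{equation}\label{duh}
\rho(t)=e^{\tau\Delta}\rho(t-\tau)+\int_0^\tau e^{s\Delta}\dv(\rho b)(t-s)\,\dd s .
\end{equation}

In Sects.\,2 and 3 we consider a solution on $[0,T)$, where $T\le\infty$, such that
\begin{equation}\label{Ebd}
E(\rho(t))\le\Lambda\qquad\text{for all }t\in[0,T).
\end{equation}
An estimate holds \emph{away from $t=0$} if, for every $t_0>0$, it holds on $[t_0,T)$ with a constant depending on $t_0$ and $\Lambda$ but not on $T$. Since $t_0$ is arbitrary, we may replace it by $2t_0$ finitely many times. This section proves

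\begin{prop}\label{holder}
Assume (\ref{Ebd}). There is $\kappa\in(0,1/8)$ such that $\|F(t)\|_{C^\kappa}+\|\vp(t)\|_{C^\kappa}\le C$ away from $t=0$.
\end{prop}

For $0<s\le1$ the heat kernel $H_s$ of $X$ satisfies
\begin{equation}\label{heat}
H_s+\sqrt s\,|\nabla H_s|+s\,|\nabla^2H_s|\lesssim\Gamma_s(x,y):=s^{-n}e^{-c\,d(x,y)^2/s},
\end{equation}
with derivatives in either variable. Also $H_s\gtrsim s^{-n}$ when $d(x,y)\le\sqrt s$. We write $\Gamma_sf$ for the integral operator with this kernel. For $s\le r^2\le1$,
\begin{equation}\label{cover}
\|\Gamma_sf\|_\infty\lesssim m_f(\sqrt s),\qquad m_{\Gamma_sf}(r)\lesssim m_f(r).
\end{equation}
The first bound follows by covering $X$ with balls of radius $\sqrt s$ and bounded overlap. The second follows in the same way from $\fint_{B_r(x)}\Gamma_s(\cdot,y)\lesssim r^{-2n}e^{-c'd(x,y)^2/r^2}$.

\begin{lem}\label{adams}
Let $1<\lambda\le2$, $1\le q<\lambda/(\lambda-1)$, $0<\tau\le1$ and $B\le A$. Suppose that functions $f_s$, $0<s<\tau$, satisfy $\|f_s\|_{1,\lambda}\le A$ and $m_{f_s}(\sqrt s)\le Bs^{-\lambda/2}$. Then
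\[
\Big\|\int_0^\tau s^{-1/2}\,\Gamma_s|f_s|\,\dd s\Big\|_{q,\lambda-1}\lesssim A^{1/q}B^{1-1/q}.
\]
\end{lem}

\begin{proof}[\bf Proof]
Fix a ball of radius $r\le1$. For $s\le r^2$ we interpolate the two bounds in (\ref{cover}). For $s>r^2$ we use the first one. The $L^q$-average of the integral over the ball is then at most a constant times
\[
\int_0^{r^2}s^{-1/2}\big(Ar^{-\lambda}\big)^{1/q}\big(Bs^{-\lambda/2}\big)^{1-1/q}\,\dd s+B\int_{r^2}^\infty s^{-(1+\lambda)/2}\,\dd s\lesssim A^{1/q}B^{1-1/q}\,r^{1-\lambda}.
\]
The integrals converge because $\lambda(1-1/q)<1<\lambda$.
\end{proof}

The density which controls the drift is
\[
\Theta_\vp(R):=\sup_{x,\;0<r\le R}r^2\fint_{B_r(x)}(n+\Delta\vp).
\]

\begin{lem}\label{lelong}
We have $\Theta_{\vp_\rho}(1)\lesssim1$ for all $\rho\in\cP$. Moreover, $\Theta_{\vp_\rho}(R)\to0$ as $R\to0$, uniformly on $\{E\le\Lambda\}$.
\end{lem}

\begin{proof}[\bf Proof]
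Work in finitely many coordinate balls in which $\omega=\ddb u$. The function $v=u+\vp$ is plurisubharmonic. By Lelong's monotonicity formula,
\[
\nu(v,z,r):=r^{2-2n}\int_{|w-z|<r}\Delta_{\mathrm{eucl}}v\,\dd w
\]
is nondecreasing in $r$. Since $\ddb v\geq0$, the functions $\Delta_{\mathrm{eucl}}v$ and $n+\Delta\vp$ are comparable. The first claim now follows from $\int(n+\Delta\vp)=n$.

If the second claim fails, there are potentials $\vp_j$ with $E\le\Lambda$, points $z_j\to z$ and radii $r_j\to0$ such that $\nu(u+\vp_j,z_j,r_j)\ge\epsilon>0$. Along a subsequence, $\vp_j$ converges in $L^1$ to an $\omega$-plurisubharmonic function $\vp$. By monotonicity and weak convergence, $\nu(u+\vp,z,2r)\ge2^{2-2n}\epsilon$ for all small $r$. So $\vp$ has a positive Lelong number at $z$.

On the other hand, $\cE(\vp_j)\ge-n\Lambda$ by (\ref{Efacts}), and $\cE$ is upper semicontinuous in $L^1$ \cite{BBGZ}. Hence $\vp$ has finite energy. Such functions have zero Lelong numbers \cite[Corollary 1.8]{GZ}, a contradiction.
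\end{proof}

\begin{lem}\label{morrey}
Assume (\ref{Ebd}) and let $0<a<1/2$. Then $\|\rho(t)\|_{3,a}\le C(\Lambda,a)\min\{t,1\}^{-n}$ on $(0,T)$.
\end{lem}

\begin{proof}[\bf Proof]
For $R\le1$ we have
\[
\nabla\big(\vp-e^{R^2\Delta}\vp\big)=-\int_0^{R^2}\nabla e^{s\Delta}(n+\Delta\vp)\,\dd s .
\]
By Lemma \ref{adams} with $(\lambda,q)=(2,3/2)$, the norm $\|\cdot\|_{3/2,1}$ of this vector field is $\lesssim\Theta_\vp(R)^{1/3}$. Since $\|\vp\|_1\lesssim1$, we also have $\|\nabla e^{R^2\Delta}\vp\|_\infty\le C_R$. Given $\epsilon>0$, Lemma \ref{lelong} therefore yields a decomposition
\[
b=b_1+b_2,\qquad\|b_1(t)\|_{3/2,1}\le\epsilon,\qquad\|b_2(t)\|_\infty\le C_\epsilon\qquad\text{for all }t<T .
\]

Put $N(t):=\|\rho(t)\|_{3,a}$. For $s\le\tau\le1$, H\"older's inequality gives
\[
\|\rho b_1\|_{1,1+a}\le\epsilon N,\qquad\|\rho b_2\|_{1,1+a}\le C_\epsilon N,\qquad m_{\rho b_2}(\sqrt s)\le C_\epsilon N\sqrt\tau\,s^{-(1+a)/2}.
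\]
We apply Lemma \ref{adams} with $(\lambda,q)=(1+a,3)$ to (\ref{duh}). As $\int\rho=1$, we obtain
\[
N(t)\le C\tau^{-n}+C\big(\epsilon+C_\epsilon\tau^{1/3}\big)\sup_{[t-\tau,\,t]}N .
\]
Choose $\epsilon$, and then $\tau_0\le1$, so that the coefficient of the supremum is at most $2^{-n-1}$ for $\tau\le\tau_0$.

Let $w(t):=\min\{t,\tau_0\}$. For $T'<T$ let $S:=\max_{[0,T']}w^nN$, which is finite. Take $\tau=w(t)/2$. Then $w\ge w(t)/2$ on $[t-\tau,t]$, so $w(t)^nN(t)\le2^nC+S/2$. Hence $S\le2^{n+1}C$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{holder}]
All estimates below hold away from $t=0$.\\[1mm]
\textbf{Step 1.} By Lemma \ref{morrey}, $\rho$ is bounded in $L^3$. By Theorem A, $\vp$ is bounded in some $C^\alpha$. For $\psi:=\vp-\min\vp\ge0$ we have
\[
|\nabla\vp|^2=\tfrac12\Delta(\psi^2)-\psi\Delta\vp\le\tfrac12\Delta(\psi^2)+n\psi .
\]
Moreover, $\|e^{s\Delta}\Delta f\|_\infty\lesssim s^{\alpha/2-1}\|f\|_{C^\alpha}$ by (\ref{heat}). Therefore
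\begin{equation}\label{kato}
\big\|e^{s\Delta}|b|^2\big\|_\infty+\big\|e^{s\Delta}\dv b\big\|_\infty\le Cs^{\alpha/2-1}\qquad\text{for }0<s\le1 .
\end{equation}
\textbf{Step 2.} Let $a:=\alpha/4$. By (\ref{kato}) and the lower bound on $H_s$, we have $\|b\|_{2,1-2a}\le C$. Lemma \ref{morrey} with this $a$ then gives $\|\rho b\|_{1,1-a}\le C$. By (\ref{heat}) and (\ref{cover}), the function $u_s:=e^{s\Delta}\dv(\rho b)$ satisfies
\[
\|u_s\|_\infty+\sqrt s\,\|\nabla u_s\|_\infty\le Cs^{a/2-1}.
\]
With $\kappa:=a/2$ we get $\|u_s\|_{C^\kappa}\le Cs^{a/4-1}$, which is integrable at $s=0$. So (\ref{duh}) yields $\|\rho\|_{C^\kappa}\le M$ for a constant $M$.\\[1mm]
\textbf{Step 3.} It remains to bound $\rho$ from below. We use Nash's logarithmic argument \cite{Na}. The function $v:=\log(M/\rho)\ge0$ satisfies
\begin{equation}\label{logeq}
\partial_tv-\Delta v=-|\nabla v|^2+b\cdot\nabla v-\dv b\le-\tfrac12|\nabla v|^2+\tfrac12|b|^2-\dv b .
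\end{equation}
Let $y:=\int v$. The set $\{\rho\ge1/2\}$ has measure at least $1/(2M)$, and $v\le\log(2M)$ on it. By Poincar\'e's inequality, $\int|\nabla v|^2\ge c\,(y-\log(2M))_+^2$. Integrating (\ref{logeq}) gives $y'\le C-c'y^2$. Hence $y\le C$ away from $t=0$.

Finally we apply Duhamel's formula to (\ref{logeq}) and use (\ref{kato}). This gives $v(t)\le C\tau^{-n}y(t-\tau)+C\tau^{\alpha/2}$ for a fixed small $\tau$. So $v$ is bounded.
\end{proof}

\section{\large Higher-order estimates}

We now upgrade the H\"older bound to bounds of every order.

\begin{prop}\label{smooth}
Assume (\ref{Ebd}). For every $k$, we have $\|F(t)\|_{C^k}+\|\vp(t)\|_{C^k}\le C_k$ away from $t=0$.
\end{prop}

We need two elliptic lemmas. In both, $\rho=e^F\in\cP$, $\vp=\vp_\rho$ and $\|F\|_\infty\le L$, and constants may depend on $L$. By Theorem A, $\mathrm{osc}\,\vp\le C$. The first lemma is B\l ocki's gradient estimate \cite{Bl}, with the dependence on $\nabla F$ made explicit.

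\begin{lem}\label{grad}
For every $\epsilon>0$, we have $\|\nabla\vp\|_\infty\le\epsilon\|\nabla F\|_\infty+C_\epsilon$.
\end{lem}

\begin{proof}[\bf Proof]
Let $-B\le0$ be a lower bound for the bisectional curvature of $\omega$. Put $Q:=|\nabla\vp|^2$, $\psi:=\vp-\min\vp$ and $\chi(s):=(B+1)s+\log(1+s)$. We may assume $Q\not\equiv0$.

At a maximum point $x_0$ of $\log Q-\chi(\psi)$, take normal coordinates in which $\omega_\vp$ is diagonal with eigenvalues $\lambda_i$. Let $S:=\sum\lambda_i^{-1}$. Differentiating the Monge-Amp\`ere equation gives
\[
\Delta_\vp Q\ge-2|\nabla F|\sqrt Q-BQS+\sum_{i,j}\lambda_i^{-1}|\vp_{ij}|^2 .
\]
At $x_0$ we have $Q_i=\chi'Q\vp_i$, that is, $\sum_j\vp_{ij}\vp_{\bar j}=(\chi'Q-\lambda_i+1)\vp_i$. By the Cauchy-Schwarz inequality,
\[
\sum_j|\vp_{ij}|^2\ge\big(\chi'^2Q-2\chi'\lambda_i\big)|\vp_i|^2 .
\]
Hence $\Delta_\vp\log Q\ge-2|\nabla F|Q^{-1/2}-BS-2\chi'$ at $x_0$. Since $\Delta_\vp\psi=n-S$, the maximum principle yields
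\[
(\chi'-B)S-\chi''\sum_i\lambda_i^{-1}|\vp_i|^2\le(n+2)\chi'+2|\nabla F|Q^{-1/2}.
\]
Here $1\le\chi'-B\le2$ and $-\chi''\ge(1+\mathrm{osc}\,\vp)^{-2}$.

Let $\epsilon'>0$. Either $\sqrt Q\le\epsilon'|\nabla F|$ at $x_0$, or the right-hand side is at most $C+2/\epsilon'$. In the second case $S$ is bounded. Then each $\lambda_i\le e^LS^{n-1}$ is bounded, and so $Q(x_0)\le C_{\epsilon'}$. Since $\max Q\le CQ(x_0)$ with $C$ independent of $\epsilon'$, the lemma follows.
\end{proof}

The second lemma belongs to the Green's function estimates of Guo-Phong-Sturm \cite{GPS} and Guedj-T\^o \cite{GT}. We include a proof by their method of auxiliary equations.

\begin{lem}\label{green}
Let $q>n$. Every smooth function $u$ satisfies $\|u\|_\infty\le C\big(\|\Delta_\vp u\|_q+\|u\|_1\big)$.
\end{lem}

\begin{proof}[\bf Proof]
Put $f:=\Delta_\vp u$ and normalize so that $\|f\|_q+\|u\|_q=1$. Then $U:=(1+f^2+u^2)^{1/2}$ satisfies $\|U\|_q\le2$. Solve
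\[
\omega_\psi^n=c^nU^n\omega_\vp^n,\qquad\int\psi=0,\qquad\text{where }c^{-n}=\int U^n\rho\in\big[1,2^ne^L\big].
\]
The density is bounded in $L^{q/n}$, so $|\psi-\vp|\le C$ by Theorem A. The arithmetic-geometric mean inequality gives $\Delta_\vp(\psi-\vp)\ge ncU-n$.

At a maximum point of $\pm u+\frac2{nc}(\psi-\vp)$ we get $0\ge-U+2U-2/c$. Thus $|u|\le U\le2/c$ at that point, and so $\pm u\le C$ everywhere. This proves $\|u\|_\infty\le C(\|f\|_q+\|u\|_q)$. We conclude with $\|u\|_q\le\|u\|_1^{1/q}\|u\|_\infty^{1-1/q}$ and Young's inequality.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{smooth}]
We work away from $t=0$ and write $\dot\vp:=\partial_t\vp$. By (\ref{flow}) and (\ref{diss}),
\begin{equation}\label{peq}
\Delta_\vp\dot\vp=\partial_tF=\Delta p+\nabla F\cdot\nabla p,\qquad\partial_tp-\Delta p=\nabla F\cdot\nabla p+\gamma\dot\vp .
\end{equation}
By Proposition \ref{holder}, $p$ is bounded in $C^\kappa$. Fix $q>2n/\kappa$ and put $Y(t):=1+\|p(t)\|_{W^{2,q}}$.\\[1mm]
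\textbf{Step 1.} Interpolation between $C^\kappa$ and $W^{2,q}\subset C^{1,1-2n/q}$ gives
\[
\|\nabla p\|_\infty\le CY^\theta,\qquad\text{where }\theta:=\frac{1-\kappa}{2-2n/q-\kappa}<\frac12 .
\]
We have $\nabla F=\nabla p-\gamma\nabla\vp+\nabla h$. Lemma \ref{grad} with $\epsilon|\gamma|\le1/2$ therefore yields
\begin{equation}\label{gradF}
\|\nabla F\|_\infty\le2\|\nabla p\|_\infty+C,\qquad\|\nabla F\cdot\nabla p\|_\infty\le CY^{2\theta}.
\end{equation}
\textbf{Step 2.} Pointwise, $|\nabla\dot\vp|^2\le(n+\Delta\vp)|\nabla\dot\vp|_\vp^2$. Recall that $\int(n+\Delta\vp)=n$ and that $F$ is bounded. Hence
\[
\|\nabla\dot\vp\|_1^2\le C\int|\nabla\dot\vp|_\vp^2\,\rho=-C\int\dot\vp\,\partial_t\rho=C\int\rho\,\nabla p\cdot\nabla\dot\vp\le C'\|\nabla p\|_\infty\|\nabla\dot\vp\|_1 .
\]
As $\int\dot\vp=0$, Poincar\'e's inequality gives $\|\dot\vp\|_1\le CY^\theta$. By (\ref{peq}), (\ref{gradF}) and Lemma \ref{green}, we also have $\|\dot\vp\|_\infty\le CY$. Therefore $\|\dot\vp\|_q\le CY^{1-(1-\theta)/q}$, and
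\begin{equation}\label{sub}
\|\partial_tp-\Delta p\|_q\le CY^\vartheta\qquad\text{for some }\vartheta<1 .
\end{equation}
\textbf{Step 3.} Take a time interval $[t_1,t_1+\ell]$ of fixed small length $\ell\le1$, and let $\zeta(t):=t-t_1$. We apply the $L^q$-estimate for the heat equation to $\zeta p$. Since $p$ is bounded and $\zeta\le1$, (\ref{sub}) gives
\[
\|\zeta p\|_{W^{2,1}_q}\le C+C\|\zeta Y\|_{L^q(t_1,t_1+\ell)}^{\vartheta}\le C'+C'\|\zeta p\|_{W^{2,1}_q}^\vartheta .
\]
So $\zeta p$ is bounded in $W^{2,1}_q$. As $q>2n+2$, the parabolic Sobolev embedding bounds $\nabla p$ at time $t_1+\ell$. By (\ref{gradF}), $\nabla F$ is bounded away from $t=0$.\\[1mm]
\textbf{Step 4.} By Theorem A(2), $\vp$ is bounded in $W^{3,q}$ for every finite $q$. In particular, $\omega_\vp$ is uniformly equivalent to $\omega$, and $(\rho,\vp)$ is bounded in $C^r\times C^{r+2}$ for $r=3/4$.

Suppose this bound holds for some $r\in\{3/4,5/4,7/4,\dots\}$. We insert $\|e^{s\Delta}\dv f\|_{C^{r+1/2}}\lesssim s^{-3/4}\|f\|_{C^r}$ into (\ref{duh}) and find that $\rho$ is bounded in $C^{r+1/2}$. Schauder estimates for the differentiated Monge-Amp\`ere equation then bound $\vp$ in $C^{r+5/2}$. Induction finishes the proof.
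\end{proof}

\section{\large Long-time behavior: general K\"ahler case}

In this section $X,\omega,h$ and $\gamma$ are arbitrary. The following criterion reduces global existence and convergence to energy bounds.

\begin{prop}\label{crit}
Suppose that $E$ or $\Ent$ is bounded along a solution on $[0,T_*)$. Then $T_*=\infty$, and $(\rho(t),\vp(t))$ converges in $C^\infty$ to a stationary solution.
\end{prop}

\subsection{\normalsize Proof of Proposition \ref{crit}}

Since $\delta>0$, an entropy bound implies an energy bound. So Proposition \ref{smooth} applies, and it also bounds $\partial_t\rho$ in every $C^k$. If $T_*$ were finite, then $\rho(t)$ would converge smoothly to an element of $\cP$ as $t\to T_*$, and the solution could be continued. Thus $T_*=\infty$.

The free energy is bounded below along the solution, so $\mathcal D$ is integrable in time. Choose $t_j\to\infty$ with $\mathcal D(t_j)\to0$ and $\rho(t_j)\to\rho_\infty$ in $C^\infty$. Then $\rho_\infty\in\cP$ is stationary, and $e(t):=\cF(\rho(t))-\cF(\rho_\infty)$ decreases to $0$. We may assume $e>0$, since otherwise the solution is eventually stationary.

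To obtain the full limit we use Simon's method \cite{Si}. We need the following form of the \L ojasiewicz-Simon inequality \cite[Theorem 2]{FM}. Let $\mathcal X$ be a Banach space continuously embedded in $L^2$. Let an analytic function $f$ have an analytic $L^2$-gradient $\mathcal M:\mathcal X\to\mathcal X$ near a critical point $0$, and let $\mathcal M'(0)$ be Fredholm of index zero. Then $|f(u)-f(0)|^\beta\le C\|\mathcal M(u)\|_{\mathcal X}$ near $0$, for some $\beta<1$.

We take $\mathcal X=\{u\in H^k:\int u=0\}$ with $k>n+2$, and $f(u)=\cF(\rho_\infty+u)$. The gradient is $\mathcal M=p-\int p$. Both are analytic, by the discussion at the start of Sect.\,2. The operator $\mathcal M'(0)$ is the sum of the isomorphism $u\mapsto u/\rho_\infty-\int u/\rho_\infty$ and of $\gamma$ times the derivative of $\rho\mapsto\vp_\rho$. The latter maps into $H^{k+2}$, so it is compact. Hence the inequality applies.

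Along the flow, $\|\mathcal M\|_2\le C\mathcal D^{1/2}$, and $\mathcal M$ is bounded in every $H^m$. By interpolation there is $\beta'<1$ such that $e^{\beta'}\le C\mathcal D^{1/2}$ whenever $\rho(t)$ lies in a fixed $H^k$-neighborhood of $\rho_\infty$. At such times,
\[
-\frac{\dd}{\dd t}\,e(t)^{1-\beta'}\ge c\,\mathcal D^{1/2}\ge c'\|\partial_t\rho\|_{H^{-1}} .
\]
So $\|\rho(t)-\rho(t_j)\|_{H^{-1}}\le Ce(t_j)^{1-\beta'}$ for as long as the solution stays in the neighborhood after $t_j$. By interpolation, the distance in $H^k$ is also uniformly small for large $j$. The solution therefore never leaves the neighborhood, and it converges to $\rho_\infty$. Proposition \ref{smooth} gives convergence in $C^\infty$. \qed

\subsection{\normalsize Proof of (1) in Theorem \ref{main3}}

The endpoint rests on the following improvement of (\ref{delta}).

\begin{lem}\label{improve}
Let $0<\lambda<\delta$ and $c>0$. If $\rho\in\cP$ and $\rho\ge2c$, then
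\[
\Ent(\rho)\ge\lambda\Big(1+\frac cn\Big)E(\rho)-C_\lambda .
\]
\end{lem}

\begin{proof}[\bf Proof]
Note that $c\le1/2$. Put $\sigma:=(\rho-c)/(1-c)\in\cP$ and $\vp:=\vp_\rho$. By (\ref{Efacts}) and $\int\vp=0$,
\[
(1-c)E(\sigma)\ge(1-c)\cE(\vp)-\int\vp\rho=E(\rho)+cJ(\vp)\ge\Big(1+\frac cn\Big)E(\rho).
\]
We also have
\[
(1-c)\Ent(\sigma)=\int(\rho-c)\log(\rho-c)-(1-c)\log(1-c)\le\int\rho\log_+\rho+\frac1e\le\Ent(\rho)+1 .
\]
Now apply $\Ent(\sigma)\ge\lambda E(\sigma)-C_\lambda$, which holds by (\ref{delta}).
\end{proof}

\begin{proof}[\bf Proof of (1) in Theorem \ref{main3}]
If $\gamma<\delta$, choose $\lambda$ with $\max\{\gamma,0\}<\lambda<\delta$. Then $\cF\ge(\lambda-\gamma)E-C$. Since $\cF$ decreases, Proposition \ref{crit} applies.

Now let $\gamma=\delta$ and suppose that $T_*<\infty$. Since $\gamma>0$ and $\Delta\vp>-n$,
\[
\partial_t\rho\ge\Delta\rho+b\cdot\nabla\rho-A\rho,\qquad\text{where }A:=n\gamma+\max\Delta h .
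\]
By the minimum principle, $\rho\ge2c:=e^{-AT_*}\min\rho_0$ on $[0,T_*)$. Choose $\lambda<\delta$ with $\lambda':=\lambda(1+c/n)>\delta$. Lemma \ref{improve} gives
\[
\cF(\rho_0)\ge\cF(\rho(t))\ge(\lambda'-\delta)E(\rho(t))-C\qquad\text{on }[0,T_*).
\]
So the energy is bounded. Proposition \ref{crit} then gives $T_*=\infty$, a contradiction.
\end{proof}

\section{\large Long-time behavior: Fano case}

Throughout this section we assume (\ref{fano}). The remaining results all follow from one exact identity.

\begin{prop}\label{virial}
Let $\gamma\in\mathbb R$ and $\xi\in\cK$. Along every solution, $\mu(t):=\int\xi\rho(t)$ satisfies
\begin{equation}\label{vir}
\mu'=\Fut(\xi)+(\gamma-1)\mu .
\end{equation}
\end{prop}

\begin{proof}[\bf Proof]
We combine two classical identities for the holomorphic field $W:=g^{j\bar k}\xi_{\bar k}\partial_j$.

Let $\omega_s:=\omega_{s\vp}$ and $\xi_s:=\xi+sW\vp$ for $0\le s\le1$. Then $W=g_s^{j\bar k}(\xi_s)_{\bar k}\partial_j$. An integration by parts gives
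\[
\frac{\dd}{\dd s}\int_X\xi_s\,\omega_s^n=\int_X\big(W\vp+\xi_s\Delta_{s\vp}\vp\big)\,\omega_s^n=0 .
\]
Comparing the real parts at $s=0$ and $s=1$, we obtain
\begin{equation}\label{id1}
\int\rho\,\nabla\xi\cdot\nabla\vp=-\int\xi\rho .
\end{equation}

Next, $\partial_{\bar l}\Delta\xi=-R_{j\bar l}W^j$ and $\xi_{\bar l}=g_{j\bar l}W^j$. By (\ref{fano}), $\partial_{\bar l}(Wh)=(R_{j\bar l}-g_{j\bar l})W^j$. So $\Delta\xi+Wh+\xi$ is holomorphic, hence constant. We take the real part and integrate to identify the constant:
\begin{equation}\label{id2}
\Delta\xi+\nabla h\cdot\nabla\xi+\xi=\Fut(\xi).
\end{equation}

By (\ref{flow}), $\mu'=\int\rho\,(\Delta\xi+\nabla h\cdot\nabla\xi-\gamma\nabla\vp\cdot\nabla\xi)$. Inserting (\ref{id1}) and (\ref{id2}) gives (\ref{vir}).
\end{proof}

\subsection{\normalsize Proof of Theorem \ref{main1}}

Here $\gamma=1$, and $\omega$ is invariant under a maximal compact subgroup $K$ of $G$. Then $K$ is the identity component of the group of holomorphic isometries. Since $H^1(X,\mathbb R)=0$, its action is Hamiltonian. Thus the fields $\nabla\xi$ with $\xi\in\cK$ are exactly the elements of $i\,\mathrm{Lie}\,K$. Let $\Phi^\xi_s\in G$ be the flow of $\nabla\xi$.

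A non-zero $\xi\in\cK$ is a Morse-Bott function with even indices, and its only local maxima are global maxima \cite{Fr,At}. The points which flow into other critical components form a finite union of submanifolds of positive codimension. Therefore
\begin{equation}\label{morse}
\xi\big(\Phi_s^\xi(x)\big)\nearrow\max\xi\qquad\text{as }s\to\infty,\text{ for almost every }x .
\end{equation}

\begin{lem}\label{KE}
If $X$ has a K\"ahler-Einstein metric, then every solution has bounded entropy on $[0,T_*)$.
\end{lem}

\begin{proof}[\bf Proof]
\textbf{Step 1.} Applying (\ref{vir}) to a stationary solution shows that $\Fut=0$ on $\cK$. So every solution satisfies
\begin{equation}\label{cons}
\int\xi\rho(t)=\int\xi\rho_0\qquad\text{for all }\xi\in\cK\text{ and }t<T_* .
\end{equation}
\textbf{Step 2.} By Theorem B and (\ref{diss}), there are $g_t\in G$ with $J(g_t^*\omega_{\vp(t)})\le C$. Let $\sigma_t\in\cP$ be the density of $g_t^*\omega_{\vp(t)}^n$. Then $E(\sigma_t)\le nC$ and $\cF(\sigma_t)=\cF(\rho(t))\le\cF(\rho_0)$. So $\Ent(\sigma_t)$ is bounded. If $G$ is trivial, we are done.

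Otherwise, $G$ is the complexification of $K$ by Matsushima's theorem \cite{Mat}. The Cartan decomposition gives $g_t=\Phi^{\xi_t}_{s_t}\circ k_t$ with $k_t\in K$, $s_t\ge0$, $\xi_t\in\cK$ and $\|\xi_t\|_2=1$. Since $k_t$ preserves $\dd V$, we can absorb it into $\sigma_t$. Thus
\begin{equation}\label{push}
\rho(t)\,\dd V=\big(\Phi^{\xi_t}_{s_t}\big)_*\big(\sigma_t\,\dd V\big),\qquad\Ent(\sigma_t)\le C .
\end{equation}
\textbf{Step 3.} We claim that $s_t$ is bounded. Suppose that $s_j:=s_{t_j}\to\infty$. Along a subsequence, $\xi_j:=\xi_{t_j}$ converges smoothly to some $\xi\ne0$ in $\cK$. By the entropy bound, we may also assume that $\sigma_j:=\sigma_{t_j}$ converges weakly in $L^1$ to a probability density $\sigma$.

Fix $s>0$. A function increases along its own gradient flow. So for large $j$, (\ref{cons}) and (\ref{push}) give
\[
\int\xi_j\rho_0=\int\big(\xi_j\circ\Phi^{\xi_j}_{s_j}\big)\,\sigma_j\ge\int\big(\xi_j\circ\Phi^{\xi_j}_{s}\big)\,\sigma_j .
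\]
Let $j\to\infty$ and then $s\to\infty$. By (\ref{morse}) we obtain $\int\xi\rho_0\ge\max\xi$. This is impossible, because $\rho_0>0$ and $\xi$ is not constant.

Hence the maps $\Phi^{\xi_t}_{s_t}$ stay in a compact subset of $G$. Their Jacobians are bounded above and below, so (\ref{push}) bounds $\Ent(\rho(t))$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main1}]
If $X$ is K-polystable, it has a K\"ahler-Einstein metric \cite{CDS,T15}. Lemma \ref{KE} and Proposition \ref{crit} then give $1\Rightarrow3$. The implication $3\Rightarrow2$ is clear. If Statement 2 holds, Proposition \ref{crit} produces a K\"ahler-Einstein metric, and $X$ is K-polystable by \cite{B16}. This last implication does not use the symmetry of $\omega$.
\end{proof}

\subsection{\normalsize Proof of Theorem \ref{main2}}

If $X$ is K-semistable, then $\delta\ge1$. So all solutions are global by Theorem \ref{main3}(1). If one of them had bounded entropy, then $X$ would be K-polystable by the implication $2\Rightarrow1$. This proves (1).

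For (2), $G$ is the semidirect product of the complexification of $K$ and the unipotent radical. The Futaki character vanishes on the unipotent radical \cite{Mab}. On the field $W$ associated with $\xi\in\cK$ it equals $\int Wh$, which is $\Fut(\xi)$ because $h$ is $K$-invariant. So there is $\xi\in\cK$ with $\Fut(\xi)>0$. For any such $\xi$, (\ref{vir}) gives
\[
\int\xi\rho_0+t\Fut(\xi)=\int\xi\rho(t)\le\max\xi\qquad\text{for all }t<T_* .
\]
This is the stated bound on $T_*$. By Proposition \ref{crit}, the entropy is unbounded as $t\to T_*$, and hence so is $\|\rho(t)\|_\infty$. \qed

\subsection{\normalsize Proof of (2) in Theorem \ref{main3}}

It remains to find a solution with $T_*<\infty$ for each $\gamma>\delta$.

Suppose first that $\gamma>1$. The torus action gives a non-zero $\xi\in\cK$. Choose $\rho_0$ with $\Fut(\xi)+(\gamma-1)\int\xi\rho_0\ne0$. If the solution were global, (\ref{vir}) would force $|\mu(t)|\to\infty$. This contradicts $|\mu|\le\|\xi\|_\infty$.

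Now suppose that $\delta<\gamma\le1$. Let $P=\{x:\langle x,v_i\rangle\ge-1\text{ for all }i\}$ be the anticanonical polytope, and let $\bar x$ be its barycenter. By \cite{BJ} (see also \cite{Li}),
\[
\delta=\min_i\frac1{1+\langle\bar x,v_i\rangle}.
\]
Let $v$ be a $v_i$ which attains the minimum, and let $\mathbf x:X\to P$ be the moment map of $\omega$. It pushes $\dd V$ forward to the normalized Lebesgue measure on $P$.

In logarithmic coordinates $(y,\theta)$ on the open orbit, $\mathbf x$ is the gradient of a convex potential $u(y)$, and $e^h\dd V$ is proportional to $e^{-u}\,\dd y\,\dd\theta$ \cite{WZ}. Hence $\int\mathbf x\,e^h=0$. Integrating (\ref{id2}) against $e^h$ shows that $\Fut(\xi)=\int\xi e^h$ on $\cK$. For $\xi:=\langle\bar x-\mathbf x,v\rangle\in\cK$ we therefore obtain
\[
\Fut(\xi)=\langle\bar x,v\rangle=\frac1\delta-1,\qquad\max\xi=\frac1\delta .
\]
Since $\mu\le1/\delta$ and $\gamma\le1$, (\ref{vir}) yields
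\[
\mu'\ge\frac1\delta-1-\frac{1-\gamma}\delta=\frac{\gamma-\delta}\delta>0 .
\]
As $\mu$ is bounded, every solution has $T_*<\infty$. \qed

\end{document}
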